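\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\cig}{\mathrm{Cigar}\times\R}

\begin{document}
\title[Flying wings as singularity models]{Flying wings as Type II singularity models of the Ricci flow in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the extinction of complete, $O(2)$-invariant Ricci flows of finite volume on $\R^2\times S^1$ whose end is a thin hyperbolic cusp times a circle. The maximum curvature is asymptotic to $(1+2T)/(T-t)^2$. In an outer region the solution is described by a front which moves by the eikonal equation on a flat cone. In an inner region it converges to the cigar times a line at the regular points of the front, and to a {\em flying wing} at each corner. As a consequence, flying wings of every angle $\theta\in(0,\pi)$ are finite time singularity models of complete Ricci flows on $\R^3$ that start with bounded curvature. A single solution can produce a whole interval of angles.
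\end{abstract}
\maketitle

\section{Introduction}

We consider the Ricci flow
\begin{equation}\label{eqn-rf}
\partial_t g=-2\,\Ric
\end{equation}
in the class of complete solutions whose curvature is bounded on compact subintervals of the maximal interval of existence $[0,T)$. A singularity at $T<\infty$ is of Type II if $(T-t)\sup|\Rm|$ is unbounded. Our subject is the question of which solitons model such singularities.

In dimension two the basic example is the extinction of a plane of finite area. King \cite{K} predicted that a cigar soliton travels out along a hyperbolic cusp and reaches infinity at time $T$. Daskalopoulos and Hamilton \cite{DH} showed that the width is comparable to $T-t$ and the maximum curvature $R_{\max}$ to $(T-t)^{-2}$. The profile was obtained by Daskalopoulos and del Pino \cite{DD} for radial solutions, and by Daskalopoulos and Sesum \cite{DS2} for all bounded, compactly supported data.

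In dimension three, Hamilton's analysis \cite{H2,H3} of Type II singularities leads to steady gradient solitons. A nonflat, simply connected one is asymptotic to a flat sector of some angle $\theta\in[0,\pi]$. It is the Bryant soliton if $\theta=0$, and $\cig$ if $\theta=\pi$; see \cite{L3}. Those with $0<\theta<\pi$ are the {\em flying wings}, which were conjectured by Hamilton and constructed by Lai \cite{L1,L2}.

The Bryant soliton is a singularity model \cite{GZ,AIK,W}. So is $\cig$, as one sees by multiplying the planar example by a circle. The flying wings are collapsed, so Perelman's theorem \cite{P} excludes them on closed manifolds. Complete solutions can also become singular at spatial infinity (see for instance \cite{CIKS}), but to our knowledge none was known to form a wing. We show that all the remaining angles occur.

\begin{thm}\label{Mth0}
Let $I\subset(0,\pi)$ be a compact interval. There is a complete metric on $\R^2\times S^1$, of finite volume and bounded curvature, whose Ricci flow becomes singular at a finite time $T$, with
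$$\lim_{t\to T}\,(T-t)^2R_{\max}(t)=1+2T,$$
and has the following property. For every $\theta\in I$ there are points $(p_i,t_i)$, with $t_i\to T$ and $R(p_i,t_i)/R_{\max}(t_i)\to1$, at which the flows rescaled by $R(p_i,t_i)$ converge smoothly to a flying wing of angle $\theta$.
\end{thm}

The lift of this solution to $\R^3$ has the same blow-up limits.

Theorem \ref{Mth0} follows from a description of the extinction of a class of solutions, which we now define. Let $M=\R^2\times S^1$, with polar coordinates $(x,\varphi)$ on $\R^2$ and with $y\in S^1=\R/\Z$. An $O(2)$-invariant metric has the form
$$g=h+f^2d\varphi^2,$$
where $h$ is a metric and $f$ is a function on the {\em base} $\Sigma=[0,\infty)\times S^1$. The circle $x=0$ is the {\em axis}. Fix $0<\ell_-<\ell_+<\pi$ and take as initial data
\begin{equation}\label{eqn-g0}
g_0=dx^2+\ell(x)^2dy^2+\e^2\,(1+\psi(x,y))^2F_\e(x)^2\,d\varphi^2 .
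\end{equation}
The smooth function $\ell:\R\to[\ell_-,\ell_+]$ is constant for $x\le3$, and all its derivatives tend to zero at infinity. The smooth function $\psi$ is supported in $1\le x\le2$. Finally
$$F_\e=\tanh(x/\e)\,\cosh(x/\e)^{-\e}\ \text{ on }[0,\tfrac12],\qquad F_\e=2^\e e^{-x}\ \text{ on }[1,\infty),$$
and a fixed cutoff joins these exponentially close expressions on $[\frac12,1]$. We call $g_0$ {\em admissible} if
$$\e+\|\psi\|_{C^4}+\|\ell'\|_{C^4}\le\delta ,$$
where $\delta>0$ is a small constant depending only on $\ell_\pm$. We shall see that $T\le2\e$. Set
$$b=\sqrt{1+2T},\qquad \Theta(t)=\ell(|\log(T-t)|)/b .$$

\begin{thm}\label{Mth1} (Inner behavior)
If $g_0$ is admissible, then $(T-t)^2R_{\max}(t)\to b^2$. There is a nonempty closed set $S\subset S^1$, whose complementary arcs we call gaps, such that the following hold, after passing to subsequences, whenever $t_i\to T$ and $\Theta(t_i)\to\Theta$.

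\noindent i. If $\liminf\,(T-t_i)^2R(p_i,t_i)>0$, the rescaled flows at $(p_i,t_i)$ converge either to $\cig$ or to a flying wing of angle $\pi-\gamma\Theta$, where $\gamma$ is the length of a gap.

\noindent ii. Every gap produces such a wing, at points with $(T-t_i)^2R(p_i,t_i)\to b^2$.
\end{thm}

To describe the outer region we introduce on $\Sigma$ the metric and the distance function
\begin{equation}\label{eqn-D}
G=\tfrac14f^2h,\qquad D(p,t)=\dist_{G(t)}(p,\text{axis}).
\end{equation}
Thus $4\pi D(p,t)$ is the least area of an invariant disc bounded by the orbit of $p$.

\begin{thm}\label{Mth2} (Outer behavior)
Let $g_0$ be admissible and let $\rho_*=\frac12b^2\,2^\e\e\, e^{-x}$. With the same set $S$, we have
$$\frac{D(x,y,t)}{T-t}-\Big(1-\frac{\rho_*}{T-t}\,\cos\big(\Theta(t)\,\dist(y,S)\big)\Big)_+\to0$$
uniformly on $M$ as $t\to T$.
\end{thm}

In other words, the surviving part of the base is circumscribed about a circle of radius $T-t$ on a flat cone of angle $\Theta$. It touches this circle in the directions $S$, and it has one corner, which carries a wing, for each gap.

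If $\psi=0$ and $\ell$ is constant, the solution is a product and $S=S^1$. This is the behavior found in \cite{DS2}, where the constant is $2T$ because the cusp has curvature $-1/2t$ instead of $-1/(1+2t)$. For a suitable $\psi$ of any fixed small size, $S$ shrinks to a point as $\e\to0$ (Proposition \ref{prop-S}). So in dimension three the planar blow-up rate persists while the profile changes. We do not treat data without symmetry, nor the question of whether a wing is determined by its angle.

The proofs rest on the estimate $D_t=-1+O((T-t)^{1/6})$, valid away from the axis. The evolution of the area of a minimal disc was used by Hamilton \cite{H4}, and second variation bounds it from the other side, in the spirit of Marques and Neves \cite{MN}. The Hamilton--Ivey estimate would give an error of order $1/|\log(T-t)|$. This is too large, because the error must be summed over $|\log(T-t)|$ dyadic scales in order to exclude neckpinches and to reach the inner region. The main new ingredient is a polynomial improvement of the pinching (Proposition \ref{prop-pinch}). We identify the limits by means of Hamilton's Harnack estimate and the results of Lai \cite{L3}, where the speed at which the edges of a wing recede also plays an essential role.

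\section{Preliminaries}\label{sec-prelim}

Throughout, $g(t)$ is the solution with admissible initial data \eqref{eqn-g0}. It is $O(2)$-invariant by uniqueness \cite{CZ}. We regard invariant functions as functions on $\Sigma$, and we write
$$\Box=\partial_t-\Delta_{g(t)},\qquad u=\log f,\qquad E=|\Rm|+|\nabla u|^2 .$$
For $x\le\frac12$ we have $-F_\e''/F_\e=(2+3\e)\e^{-2}\cosh^{-2}(x/\e)-\tanh^2(x/\e)$. Hence at $t=0$, uniformly in the data,
\begin{equation}\label{eqn-init}
\sec\ge-C,\qquad E\le C\min(x,1)^{-2},\qquad|\nabla\Rm|\le C\min(x,1)^{-3}.
\end{equation}

\subsection{Known results}
Besides Shi's estimates and Hamilton's compactness theorem, we use the following facts.

\smallskip
\noindent(F1) By \eqref{eqn-init} and the Hamilton--Ivey estimate \cite{H3}, there is a uniform $C_0$ such that $Q=R+C_0\ge1$ and $|\Rm|\le CQ$. Also $\sec\ge-\eta|\Rm|-C(\eta)$ for every $\eta>0$.

\noindent(F2) A complete, nonflat ancient solution with bounded nonnegative curvature operator satisfies $R_t\ge0$ \cite{H1} and has asymptotic volume ratio zero \cite[11.4]{P}, \cite[Lemma 3.3]{Ch}.

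\noindent(F3) A complete, simply connected eternal solution with bounded positive curvature operator, on which $R$ attains its space-time maximum, is a steady gradient soliton \cite{H2}. A complete, nonflat eternal surface of bounded curvature is a cigar \cite{DS1,Chu}.

\noindent(F4) Far from its axis, a flying wing of angle $\theta$ converges to a flat $\R^2\times S^1$. If this circle has length $2\pi$, then $\max R=4/\sin^2(\theta/2)$ \cite[Theorems 1.4--1.6]{L3}. For $\cig$ the corresponding value is $4$, attained along the axis.

\noindent(F5) Let $d\nu_{p,t;s}=H\,d\mathrm{vol}_s$, $s<t$, be the conjugate heat kernel measure. Then $\int(|\nabla\log H|^2+R)\,d\nu_{p,t;s}\le\frac3{2(t-s)}$; see \cite{P,Ba}, and \cite{CTY} for the complete case.

\subsection{A local curvature estimate}
The sectional curvatures of the planes containing $\partial_\varphi$ are $-\nabla^2f(v,v)/f$. Let $K$ be the Gauss curvature of $h$. Away from the axis we have (cf. \cite{Li,LS})
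\begin{equation}\label{eqn-ev}
\begin{gathered}
\Box u=0,\qquad\Box f^2=-4|\nabla f|^2,\qquad\Box|\nabla u|^2\le-2|\nabla u|^4,\\
\Box(2K-|\nabla u|^2)\ge(2K-|\nabla u|^2)^2 .
\end{gathered}
\end{equation}
The next lemma requires only the base to be noncollapsed. Its proof follows the scheme of Chen \cite[Section 3]{Ch}.

\begin{lem}\label{lem-pl}
For every $v>0$ there is $c>0$ with the following property. Suppose that $t_1-t_0\le cr^2$ and $\dist_t(p,\mathrm{axis})>r$ for $t\in[t_0,t_1]$. Suppose also that at time $t_0$ the ball $B_{t_0}(p,r)\subset\Sigma$ has area at least $vr^2$, and $E\le r^{-2}$ on it. Then $E\le2r^{-2}$ on $B_t(p,r/2)$ for all $t\in[t_0,t_1]$.
\end{lem}

\begin{proof}
Let $r=1$ and $t_0=0$. By continuity we may assume that $E\le4$ on $B_t(p,\frac12)$. Then $\Box\,\dist_t(p,\cdot)\ge-C$ outside this ball \cite[8.3]{P}. The localized maximum principle of \cite[Proposition 2.1]{Ch}, applied to the two inequalities in \eqref{eqn-ev}, gives $|\nabla u|\le C$ and $K\ge-C$ on $B_t(p,\frac78)$. The area of $B_t(p,\frac14)$ stays bounded below. By volume comparison, all balls of radius $s\le\frac1{16}$ centered in $B_t(p,\frac34)$ have area at least $s^2/C$.

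It follows that $|\Rm|\le C/t$ on $B_t(p,\frac58)$. Otherwise we pick points as in \cite[10.1]{P}, unwrap the circle and rescale. Since $\nabla u$ disappears in the limit, we obtain the product of a line with a nonflat ancient surface of bounded nonnegative curvature and quadratic area growth. This contradicts (F2).

By \cite[Theorem 3.1]{Ch}, a local bound $C/t$ and a local initial bound imply $|\Rm|\le C$ on $B_t(p,\frac9{16})$. Hence $\Box E\le C$ there. We compare $E$ with $1+C't+C\chi(\dist_t(p,\cdot))$, where $\chi$ increases from $0$ at $\frac12$ to $1$ at $\frac9{16}$. This gives $E\le1+C't\le2$ on $B_t(p,\frac12)$.
\end{proof}

\subsection{The reference solution}
Let $\bar g(t)=\bar h+\bar f^2d\varphi^2$ be the Ricci flow on $\R\times T^2$ starting from $dx^2+\ell^2dy^2+(2^\e\e e^{-x})^2d\varphi^2$. It exists on a uniform interval $[0,c_0]$, with uniform bounds on $\Rm$ and $\nabla\Rm$. It is diagonal and independent of $y$. By compactness on the universal cover and uniqueness, it is asymptotic as $x\to\infty$ to
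$$(1+2t)\big(dx^2+(2^\e\e e^{-x})^2d\varphi^2\big)+\ell^2dy^2 .$$
We write
$$\bar G=\tfrac14\bar f^2\bar h=d\rho^2+m^2dy^2,$$
where $\rho$ is the $\bar G$-distance to the point $x=\infty$. Both $\rho$ and $m$ are comparable to $\e e^{-x}$, and as $x\to\infty$
\begin{equation}\label{eqn-cone}
\rho\sim\tfrac12(1+2t)\,2^\e\e e^{-x},\qquad m\sim\frac{\ell\rho}{\sqrt{1+2t}},\qquad\bar f\sim\frac{2\rho}{\sqrt{1+2t}} .
\end{equation}

\begin{lem}\label{lem-ref}
Let $x_0\ge2$ and $t_1\le c_0$. If $|\Rm|+|\nabla\Rm|\le B$ on $\{x\ge x_0\}\times[0,t_1]$, then $|g-\bar g|\le C(B)\,e^{-(x-x_0)/4}$ there.
\end{lem}

\begin{proof}
We use the energy method of Kotschwar \cite{Ko}. The differences $k_0,k_1,k_2$ of the two metrics, connections and curvature tensors vanish at $t=0$. With $|k|^2=\sum|k_j|^2$, they satisfy
$$|\partial_tk_0|+|\partial_tk_1|\le C(|k|+|\nabla k_2|),\qquad|\Box k_2-\mathrm{div}\,U|+|U|\le C|k|$$
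for a certain tensor $U$. Given $x_1\ge x_0+1$, let $\zeta=e^{\min(x,x_1)-x_0}-1$ and $\mathcal E=\int_{x\ge x_0}|k|^2\zeta^2$. Integration by parts gives
$$\mathcal E'\le C\mathcal E+C\,\mathrm{vol}\{x_0\le x\le x_0+1\},$$
so $\mathcal E\le C\e e^{-x_0}$. The mean of $|k_0|^2$ over $\{x_1\le x\le x_1+1\}$ is therefore at most $Ce^{-(x_1-x_0)}$. Since $|k_0|$ is a uniformly Lipschitz function of two variables, the lemma follows.
\end{proof}

\subsection{Discs of least area}
Let $t<\min(T,c_0)$. By Lemma \ref{lem-ref} and \eqref{eqn-cone}, near the point $x=\infty$ the metric $G$ is asymptotic to flat cones of angle less than $\pi$. No shortest path passes through this point. So each $p$ is joined to the axis by a shortest path in $\Sigma$, which we call a {\em minimizer} and orient towards $p$. Its orbit is a smooth minimal disc $\Omega$. Indeed, a hypersurface which minimizes area among invariant competitors is locally area minimizing, hence regular also on the axis \cite{La}.

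\begin{lem}\label{lem-area}
For every $p$ and almost every $t$,
\begin{align}
D_t&\le-\tfrac12(1-|\nabla f|)+CD,\label{eqn-a1}\\
D_t&\le-1+|\nabla f|+\frac1{4\pi}\int_\Omega\Ric_-,\label{eqn-a2}
\end{align}
where $\Ric_-$ is the negative part of the least Ricci eigenvalue. If $B_t(p,r)$ misses the axis and $E\le Br^{-2}$ on it, then
\begin{equation}\label{eqn-a3}
D_t\ge-1-C(B)f(p)/r .
\end{equation}
\end{lem}

\begin{proof}
The function $D(p,\cdot)$ is locally Lipschitz. Where it is differentiable, $4\pi D_t$ is the derivative of the area of the fixed disc $\Omega$. Let $\mathbf n$ be the normal and $V=\Ric(\mathbf n,\mathbf n)+|\mathrm{II}|^2$. The Gauss equation reads $2V=R-2K_\Omega+|\mathrm{II}|^2$. Moreover $\int_\Omega K_\Omega=2\pi(1-f_s(p))$, where $s$ is $h$-arclength on the minimizer. Hence
$$D_t=-\frac1{4\pi}\int_\Omega\big(R-\Ric(\mathbf n,\mathbf n)\big)=-(1-f_s(p))-\frac1{4\pi}\int_\Omega V .$$
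The bounds $V\ge-C-K_\Omega$ and $V\ge-\Ric_-$ give \eqref{eqn-a1} and \eqref{eqn-a2}.

For \eqref{eqn-a3}, let $\zeta=1$ except on the last segment of length $r$, where it decreases linearly to $0$. Stability gives $\int V\zeta^2\le\int|\nabla\zeta|^2\le Cf(p)/r$. Since $|\mathrm{II}|^2\le2|\nabla u|^2$, we also have $\int V(1-\zeta^2)\le Cf(p)/r$.
\end{proof}

The scale of the solution is measured by
$$a(t)=\lim_{x\to\infty}D(x,y,t),\qquad a(0)=\tfrac\e2\,(1+O(\delta)).$$
Letting $p\to\infty$ in \eqref{eqn-a1} and \eqref{eqn-a3}, we find
\begin{equation}\label{eqn-a}
-1\le a'\le-\tfrac13 .
\end{equation}
In particular $T\le2\e<c_0$.

\section{Geometric Estimates}\label{sec-ge}

In this section we assume that, on some interval $[0,t_*]$,
\begin{equation}\label{eqn-H}
f\le\Lambda\,a,\qquad|\Rm|\le\Lambda'a^{-2}.
\end{equation}
These are the analogues of the bounds in \cite{DH}, and they will be established in Theorem \ref{thm-H}. The constants $c,C,A$ may depend on $\ell_\pm$ and $\Lambda$, but {\em not} on $\Lambda'$. The number $\delta$, which bounds $a$, is small in terms of all of these and $\Lambda'$.

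\subsection{The region ahead of the front}
Set
$$\cG=\{(p,t):D\ge Aa^2\},\qquad r(p,t)=\min(1,D/a).$$

\begin{lem}\label{lem-G}
If $A$ is large, the following hold for $(p,t)\in\cG$ and $t'\le t$.

\noindent i. $D_t\le-\frac13$ and $(p,t')\in\cG$.

\noindent ii. $E\le Cr^{-2}$ and $|\nabla\Rm|\le Cr^{-3}$ on $B_t(p,cr)$.

\noindent iii. $|g(t)-g(t')|\le C(t-t'+a^2/D)$ and $|\nabla^{g(t)}-\nabla^{g_0}|\le C/r$ at $p$.

\noindent iv. $\e e^{-x}\le Ca$ and $D\le Ca$.
\end{lem}

\begin{proof}
(i) Since $|\nabla D|\le\Lambda a/2$, the distance from $p$ to the axis is at least $2D/(\Lambda a)$. By (F1) and \eqref{eqn-H} we have $\nabla^2f\le\eta/a$, where $\eta\to0$ as $\delta\to0$. Follow the geodesic in the direction $-\nabla f$ for a length $Aa/\Lambda$. As $f$ stays positive,
$$|\nabla f|(p)\le\Lambda^2/A+\eta A/\Lambda\le\tfrac1{10}.$$
Now \eqref{eqn-a1} shows that the initial bound $D\le C\e$ persists, and that $D_t\le-\frac13$ on $\cG$. By \eqref{eqn-a}, both $D/a$ and $D/a^2$ decrease in the part of $\cG$ where $D\le a/6$. The same is true with $A/2$ in place of $A$, so no point enters $\cG$. We note also that
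\begin{equation}\label{eqn-r}
r(p,t')\ge c\min\big(1,\ r(p,t)+(t-t')/a(t)\big).
\end{equation}

(ii) Let $r_j=2^{-j}/6$ and $t_{-1}=0$. For $j\ge0$ let $t_j$ be the first time at which $D(p,\cdot)/a\le r_j$, stopping at time $t$. On $[t_{j-1},t_j]$ the distance from $p$ to the axis is at least $2r_j/\Lambda$. By (i) and \eqref{eqn-a}, $a(t_0)\le2a(t)$ and
$$t_0\le2\e,\qquad t_j-t_{j-1}\le Ca(t)r_j\le Cr_j^2/A\quad(j\ge1).$$
We apply Lemma \ref{lem-pl} on these intervals in turn, with radii $c_1r_j$ for a small constant $c_1$. On the first nontrivial interval its hypotheses follow from \eqref{eqn-init}. Each application provides the bound on $E$ needed for the next. The area hypothesis persists because, on the $g_0$-ball of radius $c_1r_j/10$, the metric has changed by a factor of at most
$$\exp\Big(C\sum_i(t_i-t_{i-1})r_i^{-2}\Big)\le\exp(C\e+C/A)\le2 .$$
So $E\le Cr^{-2}$ on a fixed ball of radius $cr$ during all of $[0,t]$. Shi's estimate, with the initial bound \eqref{eqn-init}, controls $\nabla\Rm$.

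(iii) Integrate (ii) in time, using \eqref{eqn-r}.

(iv) Since $(p,0)\in\cG$, we have $x\ge\e$. Hence $\e e^{-x}\le Cf(p,0)\le Cf(p,t)\le Ca$. By (iii), the function $\max(D,Aa^2)$ is $C$-Lipschitz with respect to $\bar G$. Thus on all of $\Sigma$
\begin{equation}\label{eqn-lip}
|\max(D,Aa^2)-a|\le C\e e^{-x},
\end{equation}
and $D\le Ca$ follows.
\end{proof}

\begin{lem}\label{lem-close}
On $\cG$ we have $|g(t)-\bar g(t)|\le C(a^{1/8}+a^2/D+|\psi|)$.
\end{lem}

\begin{proof}
Let $a=a(t)$. If $a(0)\le a^{1/2}$, then $t\le Ca^{1/2}$ and we apply Lemma \ref{lem-G}(iii) with $t'=0$. Here $|g_0-\bar g(0)|\le C(|\psi|+\e/r(p,0))$, and $\e/r(p,0)\le C(a^{1/2}+a^2/D)$ by \eqref{eqn-r}.

Otherwise choose $t'$ with $a(t')=a^{1/2}$, and $x_0\ge2$ with $\e e^{-x_0}=ca^{1/2}$. By \eqref{eqn-lip}, $r\ge\frac12$ on $\{x\ge x_0\}\times[0,t']$. Since $\e e^{-x(p)}\le Ca$, Lemma \ref{lem-ref} gives $|g-\bar g|(p,t')\le Ca^{1/8}$. We conclude by Lemma \ref{lem-G}(iii).
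\end{proof}

\subsection{Improved pinching}
We first show that, backwards in time, the heat kernel leaves the front at a definite speed.

\begin{lem}\label{lem-esc}
Let $a=a(t)$ and $0<\tau=t-t'\le a$. For every $p\in M$,
$$\int\big(1+D(\cdot,t')/a^2\big)^{-3/2}\,d\nu_{p,t;t'}\le C(1+\tau/a^2)^{-3/2}.$$
\end{lem}

\begin{proof}
By \eqref{eqn-ev} and \eqref{eqn-a1}, almost everywhere on $M$,
$$D_t+\Box f^2\le-\tfrac12+\tfrac12|\nabla f|-4|\nabla f|^2+C\e\le-\tfrac13 .$$
Using $|\nabla D|\le\Lambda a$ and (F5), we find
$$\frac d{ds}\int(D+f^2)\,d\nu_{p,t;s}\le-\frac13+\int\langle\nabla D,\nabla\log H\rangle\,d\nu_{p,t;s}\le-\frac13+\frac{Ca}{\sqrt{t-s}} .$$
Let $v$ solve $\Box v=0$ with $v=D$ at time $t'$. Integrating in $s$ gives $v(p,t)\ge\tau/4-Ca^2$. By Bochner's formula $|\nabla v|\le\Lambda a$, so $\exp(-\mu v+\mu^2\Lambda^2a^2(s-t'))$ is a supersolution of the heat equation. Taking $\mu=1/(8\Lambda^2a^2)$, we obtain
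$$\int e^{-\mu D}\,d\nu_{p,t;t'}\le Ce^{-\mu\tau/8}.$$
So the set $\{D\le\tau/16\}$ has measure at most $Ce^{-\mu\tau/16}$, and the lemma follows.
\end{proof}

\begin{prop}\label{prop-pinch}
We have $\Ric\ge-a^{-5/3}$ on $M\times[0,t_*]$.
\end{prop}

\begin{proof}
Let $\lambda_1\ge\lambda_2\ge\lambda_3$ be the eigenvalues of the curvature operator, normalized so that $R=\sum\lambda_j$. The least Ricci eigenvalue is $-N/2$, where $N=\lambda_1-R$. We have $\Box\lambda_1\le\lambda_1^2+\lambda_2\lambda_3$ in the barrier sense, and $\Box R=\lambda_1R+\lambda_2^2+\lambda_3^2+\lambda_2\lambda_3$. Therefore
\begin{equation}\label{eqn-N}
\Box N\le\lambda_1N-\tfrac12N^2,\qquad\Box Q\ge\lambda_1Q-CQ .
\end{equation}

Fix $t_1$, and let $a=a(t_1)$ and $t_0=\max(0,t_1-a)$. On $M\times[t_0,t_1]$ solve
$$\Box Z=U:=a^{-2}(1+D/a^2)^{-3/2}+a^{-1},\qquad Z(\cdot,t_0)=1 .$$
By Duhamel's formula and Lemma \ref{lem-esc}, $1\le Z\le C$. Consider the barrier
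$$P=\Big(C_1\frac{t_1-t}a+C_2a^{1/2}\Big)Q+\frac Za .$$
We choose $C_1$ so that $N\le C_1Q$. Then $N\le P$ at time $t_0$; when $t_0=0$ this follows from \eqref{eqn-init}. By \eqref{eqn-N} and $\lambda_1\le CQ$,
$$\Box P-\lambda_1P+\tfrac12P^2\ge\frac{U-C_3Q}a+\tfrac12C_2^2\,a\,Q^2,$$
where $C_3$ is independent of $C_2$ as long as $C_2a^{1/2}\le1$.

Where $D/a^2$ exceeds a large constant, Lemma \ref{lem-G} gives $Q\le C(1+a^2/D^2)\le U/C_3$. Elsewhere $U\ge ca^{-2}$, and for $C_2$ large
$$ca^{-3}+\tfrac12C_2^2aQ^2\ge\sqrt{2c}\,C_2\,Q/a\ge C_3Q/a .$$
So $P$ is a supersolution, and $N\le P$ by the maximum principle. At time $t_1$ this gives $N\le C\Lambda'a^{-3/2}\le a^{-5/3}$.
\end{proof}

\begin{prop}\label{prop-law}
On $\cG$ we have $|D_t+1|\le C(a^{1/6}+a^2/D)$.
\end{prop}

\begin{proof}
By Lemma \ref{lem-G}, $|\nabla f|+f/r\le C(a+a^2/D)$. The area element of $\Omega$ is $4\pi\,dD$, and $D\le Ca$. Hence
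$$\int_\Omega\Ric_-\le C\int_0^{Ca}\min\big(a^{-5/3},\,1+a^2/s^2\big)\,ds\le Ca^{1/6}.$$
Now apply \eqref{eqn-a2} and \eqref{eqn-a3}.
\end{proof}

\section{Inner Region Convergence}\label{sec-irc}

\subsection{Scaling and convergence}
We consider sequences of solutions $g_i$ which satisfy \eqref{eqn-H} on $[0,t_i]$, with $\alpha_i=a_i(t_i)\to0$. We assume that either $\delta_i\to0$, or the solution is fixed and $t_i\to T$. We pass to subsequences freely and often omit the index.

Define $x_i$ by $\e e^{-x_i}=\alpha_i$, and let $b=\lim\sqrt{1+2t_i}$ and $\Theta=\lim\ell(x_i)/b$. The metrics $\alpha_i^{-2}\bar G(t_i)$ converge to the flat cone of angle $\Theta\le\ell_+$. Its vertex $o$ corresponds to $x=\infty$. If $|z|$ denotes the distance to $o$, then
\begin{equation}\label{eqn-fbar}
\bar f/\alpha_i\to2|z|/b .
\end{equation}
For a direction $\omega\in S^1$ set $B_\omega(z)=|z|\cos(\Theta\,\dist(y(z),\omega))$. This function is convex, and $B_\omega\ge\kappa|z|$, where $\kappa=\cos(\ell_+/2)>0$.

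\begin{lem}\label{lem-macro}
For $\tau\le0$, the functions $D(\cdot,t_i+\alpha_i\tau)/\alpha_i$ converge locally uniformly to $(1-\tau-w)_+$, where $w$ is convex and $1$-Lipschitz, $w(o)=0$, and $w\ge\kappa|z|$.

If $t_i/\alpha_i$ is bounded, the limit domain is a disc about $o$ and $w=|z|$. If $t_i/\alpha_i\to\infty$, every point $z$ of the cone is the origin of a ray along which $w$ grows at unit rate, and $w(z)\le B_\omega(z)$ for the asymptotic direction $\omega$ of this ray.
\end{lem}

\begin{proof}
By Lemma \ref{lem-close} and Proposition \ref{prop-law}, a limit exists, is $1$-Lipschitz in space, and equals $1-\tau$ at $o$. It decreases at unit rate until it vanishes, and then it stays zero. This defines $w$. If $t_i/\alpha_i$ is bounded, then $\delta_i\to0$ and the initial data give $w=|z|$.

If $t_i/\alpha_i\to\infty$, the minimizers at time $\tau$ converge to segments along which $w$ grows at unit rate from $w(z)$ to $1-\tau$. Letting $\tau\to-\infty$ gives the ray. Its Busemann function is $B_\omega$, up to a constant. Since $w$ is $1$-Lipschitz,
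$$w(z')\ge w(z)+B_\omega(z')-B_\omega(z)\qquad\text{for all }z' .$$
So $w$ is a supremum of convex functions. Taking $z'=o$, and then $z=o$, gives the two inequalities.
\end{proof}

By Lemma \ref{lem-G}(i) and (iv), points $p_i$ with $(p_i,t_i)\in\cG$ subconverge to a point with $w\le1$, and hence $|z|\le1/\kappa$. We call $\{w=1\}$ the {\em front}.

Near a point $z_0$ of the front we use the coordinates $X=bx$ and $Y=b\Theta y$. They are conformal on the cone, and in them $\bar h$ converges to the Euclidean metric. We use them to identify directions with unit vectors of $\R^2$, and we put
$$\cK=\cK(z_0)=-\partial w(z_0).$$
Here $\partial w$ is the subdifferential, so $\cK$ is a compact convex subset of the closed unit disc. Convexity of $w$ along the segment from $o$ to $z_0$ gives
\begin{equation}\label{eqn-star}
\langle\xi,\partial_X\rangle\ge1/|z_0|\ge\kappa\qquad\text{for all }\xi\in\cK .
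\end{equation}
The next lemma carries this information down to the curvature scale.

\begin{lem}\label{lem-dir}
Let $(p_i,t_i)\in\cG$, with $p_i$ converging to a point $z_0$ of the front. Let $n_i$ be the final unit tangent of a minimizer ending at $p_i$. Then
$$\limsup\,\dist(n_i,\cK)\le C\limsup\big(\alpha_i^2/D(p_i,t_i)\big)^{1/2}.$$
\end{lem}

\begin{proof}
We may assume that $D(p_i,t_i)/\alpha^2$ is much larger than $A$. Fix a small $\eta>0$ and a unit vector $v\in\R^2$. Let $\varrho_j=2^jD(p_i,t_i)/\alpha$ for $0\le j\le J$, where $\varrho_J\in[\eta,2\eta)$. Let $s_j\le t_i$ be the time at which $D(p_i,s_j)=\alpha\varrho_j$. Suppose for now that these times exist.

Let $B_j$ be the coordinate disc of radius $c\varrho_j$ about $p_i$. On $2B_j\times[s_{j+1},s_j]$, the functions $D$ and $f$ are comparable to $\alpha\varrho_j$ and $\alpha$. By Lemma \ref{lem-G}, the curvature of $G$ is bounded there by $C(\alpha\varrho_j)^{-2}$, and its Christoffel symbols by $C/\varrho_j$. Hessian comparison shows that $D$ is semiconcave in the coordinates:
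\begin{equation}\label{eqn-sc}
\partial^2D\le C\alpha/\varrho_j .
\end{equation}
By Proposition \ref{prop-law}, on $2B_j$ we have
$$|D(\cdot,s_{j+1})-D(\cdot,s_j)-(s_j-s_{j+1})|\le C\eta_j^2\alpha\varrho_j,\qquad\eta_j^2:=\alpha^{1/6}+\alpha/\varrho_j .$$
Let $m_j$ be the essential infimum of $\partial_vD(\cdot,s_j)/\alpha$ on $B_j$. For $q\in B_j$ and $l=c\eta_j\varrho_j$,
$$\partial_vD(q,s_j)\ge\frac{D(q+lv,s_j)-D(q,s_j)}l-C\alpha\eta_j\ge\alpha(m_{j+1}-C\eta_j).$$
Summing over $j$, we get
$$m_0\ge m_J-C\alpha^{1/12}|\log\alpha|-C(\alpha/\varrho_0)^{1/2}.$$

At the top scale, \eqref{eqn-sc} and Lemma \ref{lem-macro} bound $\liminf m_J$ from below by the infimum of $-\partial_vw$ on a disc of radius $C\eta$ about $z_0$. Since $\partial w$ is upper semicontinuous, this bound tends to $(|z_0|/b)\min_{\xi\in\cK}\langle\xi,v\rangle$ as $\eta\to0$. At the bottom scale, $\frac12f\,h(n_i,\cdot)$ is a supergradient of $D$ at $p_i$, so its value on $v$ is at least $\alpha m_0$. Lemma \ref{lem-close} and \eqref{eqn-fbar} give
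$$\liminf\,\langle n_i,v\rangle\ge\min_{\xi\in\cK}\langle\xi,v\rangle-C\limsup(\alpha/\varrho_0)^{1/2}.$$
As $\cK$ is convex and $v$ is arbitrary, this is the assertion.

For small $\eta$ the times $s_j$ can fail to exist only if $t_i/\alpha_i\to0$, in which case $\cK=\{\partial_X\}$. We then stop the iteration at time $0$. At that time $D=\frac12\int_0^xf$ for $x\le1$, and the same bound on $m_J$ holds.
\end{proof}

Fix a constant $L\gg A$, independent of $\Lambda'$. By Lemma \ref{lem-dir} and \eqref{eqn-star}, at time $t_i$ we have
\begin{equation}\label{eqn-mono}
\partial_XD\ge c\,\alpha_i\qquad\text{wherever}\quad\tfrac12L\alpha_i^2\le D\le o(\alpha_i).
\end{equation}
In particular, the level set $\Gamma_i=\{D(\cdot,t_i)=L\alpha_i^2\}$ is a uniformly Lipschitz graph over the $y$-circle.

\begin{lem}\label{lem-micro}
Assume that $t_i/\alpha_i^2\to\infty$, and let $q_i\in\Gamma_i$ converge to $z_0$. The flows based at $(q_i,t_i)$ and rescaled by $\bar f(q_i,t_i)^{-2}$ subconverge to a complete, $O(2)$-invariant ancient solution with bounded nonnegative curvature and nonempty axis. At time $0$, with $d$ the distance to the axis, it has the following properties.

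\noindent i. $f\le1$, and $|f-1|\le C/d$ and $R\le C/d^2$ where $d\ge C$.

\noindent ii. Every unit ball has volume at least $c$.

\noindent iii. The asymptotic cone is a flat sector of angle $\theta\in(0,\pi]$, whose two inner normals belong to $\cK(z_0)$.

\noindent Moreover, for large $i$ every point with $D(\cdot,t_i)\le L\alpha_i^2$ is within distance $C\alpha_i$ of $\Gamma_i$.
\end{lem}

\begin{proof}
The curvature is bounded by \eqref{eqn-H}, and Lemma \ref{lem-close} prevents collapse at $q_i$. So an equivariant limit exists. It has nonnegative curvature by (F1), so $f$ is concave on its base. If there were no axis, $f$ would be a positive constant, and $D(q_i,t_i)/\alpha_i^2$ would be unbounded. Thus the base is a nonnegatively curved surface with geodesic boundary, on which $d$ is concave. Let $\hat D$ be the limit of the rescaled functions $D$. Then $\hat D\le Cd$.

Call a point {\em regular} if it is a limit of points $p_i$ with $D(p_i,t_i)\ge L\alpha_i^2$ which converge to $z_0$ in the cone. At regular points Lemma \ref{lem-close} gives, in the rescaled coordinates,
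\begin{equation}\label{eqn-flat}
|f-1|+|h-dX^2-dY^2|\le C/\hat D\le\tfrac14 .
\end{equation}
By \eqref{eqn-mono}, the coordinate lines from $q_i$ in the direction $\partial_X$ converge to a curve $\sigma(s)$, $s\ge0$, of regular points. It has speed at most $2$, and $d(\sigma(s))\ge cs$.

At a regular point, $f\ge\frac38$ on the ball of radius $d/2$, because $f$ is concave and positive. Hence $\hat D\ge cd$ there. It follows that, for a large constant $C_4$, the regular points are open and closed in the convex set $\{d\ge C_4\}$. So all points of this set are regular, and the last two bounds in (i) follow from \eqref{eqn-flat} and Lemma \ref{lem-G}.

The segments from any given point to $\sigma(s)$ subconverge to a ray. By concavity, $d$ grows along this ray at rate at least $c$, and $f$ does not decrease. Hence $f\le1$, and every point is within distance $C$ of $\{d\ge C_4\}$. Volume comparison gives (ii).

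Suppose that the last assertion of the lemma fails, with a constant $C'$ much larger than $C$. Then some point with $D\le L\alpha_i^2$ is at distance exactly $C'\alpha_i$ from $\Gamma_i$. Taking for $q_i$ the nearest point of $\Gamma_i$, we contradict the previous paragraph.

By \eqref{eqn-flat}, the base has quadratic area growth. Its double is therefore a plane asymptotic to a flat cone, and the base is asymptotic to a sector. Since $f\le1$, so is the three-manifold. By (i), $2\hat D/d\to1$ as $d\to\infty$. Under blow-down, $(X,Y)$ become isometric coordinates on the open sector, and $2\hat D$ converges to the distance from its boundary. By Lemma \ref{lem-dir} and the convexity of $\cK$, the gradient of this distance lies in $\cK$ almost everywhere. This proves (iii).
\end{proof}

\subsection{The width and curvature bounds}

\begin{thm}\label{thm-H}
There are $\Lambda,\Lambda',\delta$, depending only on $\ell_\pm$, such that \eqref{eqn-H} holds on $[0,T)$ for all admissible data. Moreover
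\begin{equation}\label{eqn-aT}
a(t)=(T-t)\big(1+O((T-t)^{1/6})\big).
\end{equation}
\end{thm}

\begin{proof}
Let $\Lambda=10/\kappa$ and let $\Lambda'$ be large, so that \eqref{eqn-H} holds with a margin at $t=0$. Suppose that there are solutions with $\delta_i\to0$, and first times $t_i$ at which $\sup f=\Lambda\alpha_i$ or $\sup|\Rm|=\Lambda'\alpha_i^{-2}$. We will show that at time $t_i$
\begin{equation}\label{eqn-imp}
f\le5\alpha_i/\kappa,\qquad|\Rm|\le C\alpha_i^{-2}.
\end{equation}
Since $C$ is independent of $\Lambda'$, this is a contradiction when $\Lambda'>C$.

On $\cG$, \eqref{eqn-imp} follows from Lemmas \ref{lem-G} and \ref{lem-close}, from \eqref{eqn-fbar}, and from $|z|\le1/\kappa$.

Suppose that $t_i/\alpha_i^2$ is bounded. Then $\sup f\le\sup f(\cdot,0)\le3\alpha_i$ by \eqref{eqn-ev}. By Proposition \ref{prop-law}, $x/\e$ is bounded outside $\cG$. In that region the flows rescaled by $\e^{-2}$ converge to $\cig$, by uniqueness. So \eqref{eqn-imp} holds.

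Suppose that $t_i/\alpha_i^2\to\infty$. Then the points outside $\cG$ appear in the limits of Lemma \ref{lem-micro}, and part (i) of that lemma gives the bound on $f$. In these limits $R(\cdot,0)$ is bounded in terms of the constant in part (ii) alone. Otherwise we could rescale a sequence of such ancient solutions at points of almost maximal curvature. Since $R_t\ge0$, we would obtain a nonflat ancient solution with bounded nonnegative curvature and positive asymptotic volume ratio, contrary to (F2). This proves \eqref{eqn-imp}.

Thus \eqref{eqn-H} holds on $[0,T)$. The curvature is unbounded as $t\to T$, so $a(t)\to0$. Letting $p\to\infty$ in Proposition \ref{prop-law} gives \eqref{eqn-aT}.
\end{proof}

\section{Outer Region Asymptotic Behavior}\label{sec-orc}

From now on the solution is fixed, and $\rho$ and $\overline{\dist}$ refer to $\bar G(T)$. All constants remain uniform over admissible data.

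By Lemma \ref{lem-G}(iv), every point $p$ leaves $\cG$ at some time $T-W(p)<T$. We put $W(p)=T$ if $p$ is never in $\cG$. Integrating Proposition \ref{prop-law}, we find
\begin{equation}\label{eqn-DW}
D(p,T-s)=(s-W(p))_++O(s^{9/8}).
\end{equation}
Let $s_*=c\,\e$, with $c$ so small that the part of $\cG$ with $t\ge T-s_*$ lies in $\{x\ge3\}$. For $s\le s_*$, Lemma \ref{lem-close} gives $G(T-s)=(1+O(s^{1/8}))\,\bar G(T)$ on the set $\{D\ge s^{3/2}\}$.

We use this in two ways. First, estimating $a$ along the line $y=y(p)$ at time $T-W(p)$ gives
\begin{equation}\label{eqn-W1}
\mathfrak e(p):=\rho(p)-W(p)\ge-CW(p)^{9/8}\qquad\text{if }W(p)\le s_* .
\end{equation}
Second, let $2W(p)\le s\le s_*$, and follow a minimizer at time $T-s$ from $p$ back to the boundary of $\cG$. We reach a point $q$ with
\begin{equation}\label{eqn-W2}
W(q)=s,\qquad\overline{\dist}(p,q)\le s-W(p)+Cs^{9/8}.
\end{equation}

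We define $S\subset S^1$ to be the set of all limits of $y(p_n)$, where $\rho(p_n)\to0$ and $W(p_n)/\rho(p_n)\to1$. It is closed. The next lemma shows that a direction which appears along some sequence of scales appears at every scale.

\begin{lem}\label{lem-chain}
For every $\omega\in S$ and $s\le s_*/2$ there is a point $q$ with
$$s\le W(q)\le2s,\qquad|\mathfrak e(q)|\le Cs^{9/8},\qquad\dist(y(q),\omega)\le Cs^{1/16}.$$
\end{lem}

\begin{proof}
Let $q_0=p_n$, for a sequence defining $\omega$ and $n$ large. By \eqref{eqn-W2} there are points $q_k$ with $W(q_k)=s_k:=2^kW(q_0)\le s_*$ and
$$\rho(q_{k+1})-\rho(q_k)\le\overline{\dist}(q_k,q_{k+1})\le s_k+Cs_k^{9/8}.$$
Together with \eqref{eqn-W1}, this gives $|\mathfrak e(q_k)|\le|\mathfrak e(q_0)|+Cs_k^{9/8}$. Hence
$$\overline{\dist}(q_k,q_{k+1})-\big(\rho(q_{k+1})-\rho(q_k)\big)\le2|\mathfrak e(q_0)|+Cs_k^{9/8}.$$
The shortest path between these two points stays in $\{\rho\ge s_k/2\}$, where $\bar G\ge d\rho^2+cs_k^2dy^2$. Therefore
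$$\dist(y(q_k),y(q_{k+1}))^2\le C\big(|\mathfrak e(q_0)|/s_k+s_k^{1/8}\big).$$
We sum the square roots until $s_k\in[s,2s]$. Since $\mathfrak e(q_0)/s_0\to0$ as $n\to\infty$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Mth2}]
Let $t_i\to T$, and let $w$ be given by Lemma \ref{lem-macro}. By \eqref{eqn-DW}, $w$ is the limit of $W/\alpha_i$.

Let $\omega\in S$. Lemma \ref{lem-chain}, applied with $s$ equal to large multiples of $\alpha_i$, shows that $w=|z|$ at arbitrarily distant points in the direction $\omega$. Since $w$ is $1$-Lipschitz, $w\ge B_\omega$. Conversely, $w/|z|\to1$ along each ray of Lemma \ref{lem-macro}. By a diagonal argument, the direction of the ray belongs to $S$. Thus $S\ne\emptyset$ and
\begin{equation}\label{eqn-w}
w=\max_{\omega\in S}B_\omega=|z|\cos\big(\Theta\,\dist(y,S)\big).
\end{equation}
Here $\Theta=\lim\Theta(t_i)$, because $\ell'\to0$. In view of \eqref{eqn-cone} and \eqref{eqn-aT}, this proves the convergence where $\rho_*/(T-t)$ is bounded. Where this ratio is large, the model vanishes, and $D\le Aa^2$ by Lemma \ref{lem-G}(iv).
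\end{proof}

\begin{prop}\label{prop-S}
Fix $\ell$, and fix $\psi=-\beta(x)\cos2\pi y$, with $\beta\ge0$ not identically zero. Then $S$ converges to $\{0\}$ as $\e\to0$.
\end{prop}

\begin{proof}
Let $\omega\in S$, and take $q$ from Lemma \ref{lem-chain} with $s=s_*/2$. Then $3\le x(q)\le C$ and $\dist(y(q),\omega)\to0$. By \eqref{eqn-DW} and \eqref{eqn-aT},
$$D(q,0)+\rho(q)=a(0)+o(\e).$$
So every limit of $q$ as $\e\to0$ lies on a shortest path from $\{x=0\}$ to $x=\infty$ for the metric
$$\lim_{\e\to0}\e^{-2}G(0)=\tfrac14(1+\psi)^2e^{-2x}(dx^2+\ell^2dy^2).$$
Any path between these sets has length at least $\frac12\int_0^\infty(1-\beta)e^{-x}dx$, with equality only for the line $y=0$.
\end{proof}

\section{Identification of the Inner Limits}\label{sec-id}

\subsection{Split and nonsplit limits}
Let $z_0$ be a point of the front. We call it a {\em corner} if $y(z_0)$ is the midpoint of a gap. If this gap has length $\gamma$, we put
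$$\theta_*=\pi-\gamma\Theta,\qquad R_*=4/\sin^2(\theta_*/2)>4 .$$
By \eqref{eqn-w}, at a corner $\cK$ is the chord joining the two unit vectors $n_\pm=(\cos\frac{\gamma\Theta}2,\pm\sin\frac{\gamma\Theta}2)$, and
\begin{equation}\label{eqn-z0}
R_*=4|z_0|^2 .
\end{equation}
At every other point of the front, $\cK$ is a single unit vector.

Let $\cL$ be the class of all limits in Lemma \ref{lem-micro} which arise from the fixed solution with given $\Theta$ and $z_0$. By Theorem \ref{thm-H}, they are eternal and have uniformly bounded curvature. Distances at two different times are comparable, so the sets $\{d\ge C_4\}$ at these times intersect. Hence Lemma \ref{lem-micro} applies at every time, with the same $z_0$. By a diagonal argument, any sequence in $\cL$, based at space-time points at bounded distance from the axis, subconverges to a member of $\cL$.

Each member of $\cL$ is diffeomorphic to $\R^3$. The two normals of its asymptotic sector make the angle $\pi-\theta$. So either $\theta=\pi$, or $z_0$ is a corner and $\theta=\theta_*$. By Gauss--Bonnet, the base has total curvature
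\begin{equation}\label{eqn-gb}
\int K=\pi-\theta .
\end{equation}
If $\theta=\pi$, the base is a flat half-plane, and the concave function $f$ depends only on $d$. By (F3) the solution is then $\cig$, and we call it {\em split}. If $\theta=\theta_*$, it is not $\cig$. By the strong maximum principle and (F3), it has positive curvature, and we call it {\em nonsplit}.

In the rest of this subsection $z_0$ is a corner.

\begin{lem}\label{lem-ridge}
For every sequence $t_i\to T$ with $\Theta(t_i)\to\Theta$, there are points $q_i\to z_0$ at which the limit is nonsplit. Moreover, every nonsplit member of $\cL$ has a nonsplit pointed limit along a sequence of times tending to $-\infty$.
\end{lem}

\begin{proof}
Let $J$ be a short closed arc centered at $y(z_0)$. At the points of the front over $J$, the unit vectors in $\cK$ have $Y$-component bounded away from zero. Enlarge $L$ if necessary; this does not change $\cL$. By Lemma \ref{lem-dir}, the same bound then holds for the final tangent of any minimizer ending at a point with $y\in J$ and $L\alpha_i^2\le D\le o(\alpha_i)$. We call the sign of this component the {\em sign} of the minimizer.

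A {\em ridge point} is a point of $\Gamma_i$ over $J$ at which minimizers of both signs end. Each sign is a closed condition, and $\Gamma_i$ is a graph. So there is a ridge point between any two points of $\Gamma_i$ over $J$ which carry opposite signs.

The limit at ridge points is nonsplit. Indeed, on $\cig$ the function $f$ is bounded below away from the axis. The two minimizers would therefore converge to distinct minimizers of $\cig$ with a common endpoint, whereas minimizers there are unique.

The signs over the two ends of $J$ are opposite, so ridge points $q_i$ exist. They converge to $z_0$, since elsewhere $\cK$ is a single vector. This proves the first assertion.

Now consider a nonsplit member of $\cL$ at any time. By the proof of Lemma \ref{lem-micro}(iii), its set $\{d\ge C_4\}$ contains limits of two sequences $p_i^\pm$ at which minimizers of opposite signs end. Follow these minimizers back to the level set $\Gamma_i$ at the corresponding time. Their signs do not change, and we reach two points at coordinate distance $O(\alpha_i)$ from each other. Since $\Gamma_i$ is uniformly Lipschitz, there are ridge points at bounded rescaled distance from $p_i^\pm$. So every time slice contains a limit of ridge points. By a diagonal argument, a pointed limit at such points as the time tends to $-\infty$ is again a limit at ridge points. It is therefore nonsplit.
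\end{proof}

\begin{prop}\label{prop-wing}
Every nonsplit member of $\cL$ is a flying wing of angle $\theta_*$, with $\max R=R_*$.
\end{prop}

\begin{proof}
{\em Step 1. On any member of $\cL$, the space-time supremum of $R$ is $4$ or $R_*$.} Since $R\le C/d^2$, the supremum is approached at bounded distance from the axis. So it is the maximum of $R$ on another member of $\cL$. By (F3), that member is $\cig$ or a wing of angle $\theta_*$. As $f\to1$ far from the axis, (F4) gives the claim.

{\em Step 2. On a nonsplit member the supremum is $R_*$.} Fix two points on the axis, and take pointed limits at both along a sequence of times tending to $-\infty$. Suppose that both limits are nonsplit. The distance between the two points is monotone in time. If it stayed bounded, it would be constant in the limit, which is impossible when $\Ric>0$. If it tended to infinity, the base would at very negative times have total curvature close to $2(\pi-\theta_*)$ or more, contrary to \eqref{eqn-gb}.

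So one of the limits is $\cig$. Since $R_t\ge0$, we have $R\ge4$ at the corresponding point at all times. If the supremum were $4$, it would be attained. By (F3) the solution would be a wing with $\max R=4$, contrary to (F4).

{\em Step 3. The supremum is attained.} By Lemma \ref{lem-ridge} and Step 2, $\sup R(\cdot,\tau)$ comes arbitrarily close to $R_*$ at arbitrarily negative times $\tau$. Since $R_t\ge0$, we conclude that $\sup R(\cdot,0)=R_*$. If a maximizing sequence went to infinity, the limit along it would be nonsplit, because $R_*>4$. Then curvature $\pi-\theta_*$ would escape to infinity in the base, contrary to the integrability of $K$. So $R$ attains its space-time maximum, and (F3) applies.
\end{proof}

\subsection{Proof of Theorem \ref{Mth1}}
Let $\liminf\,(T-t_i)^2R(p_i,t_i)>0$. By Lemma \ref{lem-G}, $D(p_i,t_i)=O(\alpha_i^2)$. So $p_i$ is at distance $O(\alpha_i)$ from $\Gamma_i$, either along a minimizer or by the last assertion of Lemma \ref{lem-micro}. Up to scaling, the limit at $p_i$ therefore belongs to $\cL$ for some point $z_0$ of the front. Proposition \ref{prop-wing} gives (i).

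On the front $|z_0|\ge1$, with equality when $y(z_0)\in S$. Together with \eqref{eqn-z0}, this shows that every member of $\cL$ satisfies $\max R\le4|z_0|^2$. Equality holds for the wings and for the limits with $y(z_0)\in S$. By \eqref{eqn-fbar} and \eqref{eqn-aT}, the value $4|z_0|^2$ corresponds to
$$R=(1+o(1))\,b^2/(T-t_i)^2$$
in the original solution. Since $\Gamma_i$ has points over $S$, we obtain $(T-t)^2R_{\max}\to b^2$. Finally, Lemma \ref{lem-ridge} and Proposition \ref{prop-wing} give (ii), with $p_i$ converging to the tip of the wing. \qed

\subsection{Proof of Theorem \ref{Mth0}}
Choose $\ell_\pm$ so that $\ell_-<\pi-\theta<\ell_+$ for all $\theta\in I$. Choose $\ell$ oscillating more and more slowly, with $\liminf\ell=\ell_-$ and $\limsup\ell=\ell_+$ at infinity. Take $\psi$ as in Proposition \ref{prop-S}, and arrange that $\|\psi\|_{C^4}+\|\ell'\|_{C^4}\le\delta/2$.

As $\e\to0$ we have $b\to1$, and $S$ has a gap of length $\gamma\to1$. Fix $\e$ so small that $\gamma\ell_-/b<\pi-\theta<\gamma\ell_+/b$ for all $\theta\in I$. Then for each $\theta\in I$ there are times $t_i\to T$ with $\gamma\,\Theta(t_i)=\pi-\theta$. Theorem \ref{Mth1}(ii) completes the proof. \qed

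\end{document}
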